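# Parker's conjecture on the smallest cusped complex hyperbolic 2-orbifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a finite-volume complex hyperbolic 2-orbifold with $c\ge1$ cusps has volume at least $c\pi^2/27$. Equality holds only for the quotients by the Eisenstein–Picard modular group and its sister. This proves Parker's 1998 conjecture, with no arithmeticity assumption.

## 1. Introduction

Let $\mathbb H$ be the complex hyperbolic plane with holomorphic sectional curvature $-1$. Let $\Gamma\subset \mathrm{PU}(2,1)$ be a non-uniform lattice, possibly with torsion.

**Previous results.** Parker [Par] proved that $\operatorname{vol}(\Gamma\backslash\mathbb H)\ge 1/4$. He found two examples of volume $\pi^2/27\approx0.3655$ and conjectured that they have minimal volume. Their groups are the Eisenstein–Picard group $\mathrm{PU}(2,1;\mathbb Z[\omega])$, where $\omega=e^{2\pi i/3}$, and a commensurable group called its sister.

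Stover [St1] proved the conjecture for arithmetic lattices, and Emery–Stover [ES] treated arithmetic lattices in higher dimensions. These results do not cover the non-arithmetic lattices of $\mathrm{PU}(2,1)$. To my knowledge, $1/4$ has remained the best general bound. Algebro-geometric bounds on the number of cusps of *manifolds* were obtained by Hwang [Hw], Di Cerbo–Di Cerbo [DD1, DD2] and Bakker–Tsimerman [BT].

**Theorem 1.** *Let $\Gamma\subset\mathrm{PU}(2,1)$ be any lattice whose quotient has $c\ge1$ cusps. Then*
$$\operatorname{vol}(\Gamma\backslash\mathbb H)\ \ge\ c\,\frac{\pi^2}{27}.$$
*Equality holds if and only if $\Gamma$ is conjugate to the Eisenstein–Picard group or to its sister. In these cases $c=1$.*

The volume is $8\pi^2/3$ times the orbifold Euler number $e$. Applying the theorem to $M/\mathrm{Aut}(M)$ gives a Hurwitz bound.

**Corollary 2.** *A non-compact finite-volume complex hyperbolic 2-manifold $M$ has at most $72\,e(M)$ holomorphic automorphisms.*

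The bound is attained by the torsion-free normal subgroups of finite index in the two extremal groups. The compact analogue of Theorem 1, conjectured in [St2], is not addressed here.

**Method.** Our approach loosely resembles the strategy of W. Liu [Liu] for minimizing volumes of log canonical surfaces. There one shrinks the boundary, applies the minimal model program to the smaller log canonical divisor, and separates cases by its Kodaira dimension. This reduces the problem to a few explicit configurations.

Here the boundary consists of the cusp curves of the toroidal compactification, and we lower their coefficients from $1$ towards $1/2$. An extremal curve that obstructs this turns out to be a triangle orbifold. A monodromy argument then shows that it is totally geodesic, of one of four types.

The cone theorem was used on smooth toroidal compactifications in [DD1]. The idea of comparing vertical translations at two cusps with short Heisenberg translations comes from [Par].

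**Results used.** Besides the standard structure of cusps and toroidal compactifications, recalled below, we use the following.

- **(A)** [Hec] For $\lambda>0$, the group generated by $z\mapsto z+\lambda$ and $z\mapsto-1/z$ is discrete if and only if $\lambda\ge2$ or $\lambda=2\cos(\pi/n)$ for an integer $n\ge3$. In the latter case it is the triangle group $(2,n,\infty)$.
- **(B)** [Fuj] Let $(X,\Delta)$ be a projective klt surface with rational boundary. If $K_X+\Delta$ is nef, it is semiample. Otherwise there is a contraction of a $(K_X+\Delta)$-negative extremal ray.
- **(C)** [Sc] Suppose $g_1,\dots,g_n\in \mathrm{GL}(V)$ have product $1$ and have no common nonzero fixed vector in $V$ or in $V^*$. Then $\sum\operatorname{rank}(g_j-1)\ge2\dim V$.
- **(D)** [Par], [St1, Theorem 1.1] The Eisenstein–Picard group and its sister are non-conjugate non-uniform lattices of covolume $\pi^2/27$.

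## 2. Cusps

### Coordinates

On $\mathbb C^3$ use the Hermitian form
$$\langle x,y\rangle=ix_1\bar y_3-ix_3\bar y_1+x_2\bar y_2 .$$
Write $(z,w)$ for $[z:w:1]$, and put $\infty=[e_1]$. Then
$$\mathbb H=\{h>0\},\qquad h(z,w)=\operatorname{Im}z-|w|^2/2 .$$
For a null vector $v$, the unitary map $T_v(x)=x+i\langle x,v\rangle v$ is a vertical translation.

A *cusp point* is a parabolic fixed point $p$ of $\Gamma$. The vertical translations in its stabilizer $\Gamma_p$ form an infinite cyclic group. Exactly one generator has the form $T_p:=T_{v_p}$. Here $v_p$ represents $p$ and is unique up to a scalar of modulus one. Define
$$\nu(p,q)=|\langle v_p,v_q\rangle|^2 .$$
This function is symmetric and $\Gamma$-invariant, and it is positive for $p\ne q$.

Conjugate $\Gamma$ so that $v_p=e_1$. Then $T_p(z,w)=(z+1,w)$. Every element of $\Gamma_p$ has the form $N(a,s)R_\zeta$ with $a\in\mathbb C$, $s\in\mathbb R$ and $|\zeta|=1$, where
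$$N(a,s)(z,w)=\bigl(z+i\bar aw+\tfrac i2|a|^2+s,\ w+a\bigr),\qquad R_\zeta(z,w)=(z,\zeta w).$$
The numbers $a$ for which some $N(a,s)$ lies in $\Gamma$ form a lattice $\Lambda\subset\mathbb C$. The rotation parts $\zeta$ form a group $\mu_m$ preserving $\Lambda$, so $m\in\{1,2,3,4,6\}$.

Conjugation by $N(b,s')$ changes $N(a,s)$ to $N(a,s\pm2\operatorname{Im}\bar ab)$. Hence
$$k:=2\operatorname{area}(\mathbb C/\Lambda)$$
is a positive integer. We call $(k,m)$ the *type* of $p$. The length $\ell$ of a shortest nonzero vector of $\Lambda$ satisfies
$$\ell^2\le k/\sqrt3;\qquad \ell^2=k/\sqrt3\ \text{ if }m=6;\qquad \ell^2=k/2\ \text{ if }m=4. \tag{1}$$

By conjugation, any pair of cusp points $p\neq q$ can be put in *standard position*: $v_p=e_1$ and $q=(0,0)$. For any cusp point $y=(z,w)\neq p$ we may then take $v_y=\sqrt{\nu(p,y)}\,(z,w,1)$. Therefore
$$\nu(q,y)=\nu(p,q)\,\nu(p,y)\,|z|^2. \tag{2}$$
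In particular, if $N(a,s)\in\Gamma$, then
$$\nu\bigl(q,N(a,s)q\bigr)=\nu(p,q)^2\bigl(s^2+|a|^4/4\bigr). \tag{3}$$

**Lemma 3.** *Let $p\ne q$ be cusp points and put $\nu=\nu(p,q)$.*

1. *The matrix $T_pT_q$ has trace $3-\nu$.*
2. *If $\nu<3$, then $\nu=4\cos^2(\pi/n)$ with $n\in\{3,4,5\}$. That is, $\nu\in\{1,\,2,\,\frac{3+\sqrt5}2\}$.*
3. *If $\nu<3$, then $R_{-1}\in\Gamma$ in standard position, and $2s\in\mathbb Z$ whenever $N(a,s)\in\Gamma$.*
4. *If $\nu=1$, then $p$ and $q$ are $\Gamma$-equivalent.*

*Proof.* In standard position $T_p$ and $T_q$ fix $e_2$. On the span of $e_1,e_3$ they act by
$$\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad\begin{pmatrix}1&0\\-\nu&1\end{pmatrix}. \tag{4}$$
This gives part 1. The Möbius group generated by these matrices is discrete. It is conjugate to a subgroup of index at most two in the group of (A) with $\lambda^2=\nu$. This gives part 2.

The product of the matrices (4) has trace $-2\cos(2\pi/n)$. Its $n$-th power is $-I$ for $n=3,5$, and its square is $-I$ for $n=4$. Thus $R_{-1}\in\Gamma$. Since $(R_{-1}N(a,s))^2=N(0,2s)$, part 3 follows.

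For $\nu=1$ the matrices generate $\mathrm{SL}_2(\mathbb Z)$, which gives part 4. ∎

Put $\nu(p)=\min\{3,\ \inf_{q\ne p}\nu(p,q)\}$, where $q$ runs over the cusp points in all orbits. Define $t(p)$ by the following table.

| $\nu(p)$ | $1$ | $2$ | $\frac{3+\sqrt5}{2}$ | $3$ |
|---|---|---|---|---|
| $t(p)$ | $1/4$ | $3/8$ | $9/20$ | $1/2$ |

Equivalently, $t(p)=\frac32(\frac12-\frac1n)$ when $\nu(p)=4\cos^2(\pi/n)$.

**Lemma 4.** *If $p$ has type $(k,m)$, then $t(p)^2k/m\ge1/24$, unless $\nu(p)=1$ and $(k,m)=(3,6)$.*

*Proof.* If $\nu(p)=3$, this follows from $k/m\ge1/6$.

Otherwise choose $q$ with $\nu(p,q)=\nu(p)=:\nu$, in standard position. Choose $N(a,s)\in\Gamma$ with $|a|=\ell$ and $|s|\le1/2$. By Lemma 3, $s^2\in\{0,1/4\}$. By (3) and Lemma 3,
$$\nu':=\nu^2(s^2+\ell^4/4)\ \in\ \{1,\,2,\,\tfrac{3+\sqrt5}2\}\cup[3,\infty). \tag{5}$$
We evaluate $\nu'$ using (1).

- Let $\nu=\frac{3+\sqrt5}2$. Type $(1,6)$ gives $\nu'=\nu^2/12\approx0.57$ or $\nu'=\nu^2/3\approx2.28$, contrary to (5). So $k/m\ge1/4$, and $t(p)^2k/m\ge81/1600>1/24$.
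- Let $\nu=2$. Type $(1,6)$ gives $\nu'\in\{1/3,4/3\}$, and type $(1,4)$ gives $\nu'\in\{1/4,5/4\}$. Both contradict (5). So $k/m\ge1/3$, and $t(p)^2k/m\ge3/64>1/24$.
- Let $\nu=1$. Then $1\le\nu'\le1/4+k^2/12$, so $k\ge3$. Unless the type is $(3,6)$, we get $k/m\ge2/3$ and $t(p)^2k/m\ge1/24$. ∎

## 3. Two rigid configurations

**Proposition 5.** *Suppose $\Gamma$ has equivalent cusp points $p\neq q$ satisfying one of the following conditions.*

- **(I)** *$\nu(p,q)=1$, and $p$ has type $(3,6)$.*
- **(II)** *$\nu(p,q)=3$, the point $p$ has type $(1,6)$, and $\nu(y,y')\ge3$ for all cusp points $y\ne y'$.*

*Then $\Gamma$ has one cusp. Each condition is satisfied by at most one conjugacy class of lattices.*

*Proof.* Put $\nu=\nu(p,q)$. In both cases $k=3/\nu$, and $\nu(y,y')\ge\nu$ for all cusp points $y\neq y'$. Put $(p,q)$ in standard position. After rotating $w$, we have $\Lambda=\ell\,\mathbb Z[\omega]$ with $\ell^2=\sqrt3/\nu$. Call a cusp point $y$ a *neighbour* if $\nu(p,y)=\nu$.

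*Step 1: the translations.* Let $N(a,s)\in\Gamma$ with $|a|=\ell$ and $|s|\le1/2$. By (3),
$$\nu\le\nu^2s^2+3/4 .$$
For both values of $\nu$ this forces $|s|=1/2$. So the translation subgroup of $\Gamma_p$ is
$$U=\langle T_p,\ N(\ell,\tfrac12),\ N(\ell\omega,\tfrac12)\rangle .$$

*Step 2: $U$ is transitive on neighbours.* Let $y=(z,w)$ be a neighbour. The computation in Step 1 also applies after conjugating by the Heisenberg translation that moves $y$ to $(0,0)$. This conjugation changes $s$ by $\pm2\operatorname{Im}\bar aw$. Hence $2\operatorname{Im}\bar aw\in\mathbb Z$ for $a=\ell$ and $a=\ell\omega$, which means that $kw\in\Lambda$.

In case (II) this says $w\in\Lambda$. In case (I), Lemma 3 gives elements of $\Gamma_p$ that act on the second coordinate as the half-turns about $0$ and about $w$. Their product shows that $2w\in\Lambda$. As $3w\in\Lambda$, we again get $w\in\Lambda$.

Using $U$, we may therefore assume $y=(x,0)$ with $x$ real and $|x|\le1/2$. By (2), $\nu(q,y)\le\nu^2/4<\nu$. Thus $y=q$.

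*Step 3: the stabilizer.* The group $\Gamma_p$ permutes the neighbours. By Step 2 it is generated by $U$ and the elements fixing $q$. The latter are rotations $R_\zeta$. Hence
$$\Gamma_p=\langle U,\ R_\zeta:\zeta\in\mu_6\rangle .$$

*Step 4: an inversion.* Choose $\gamma\in\Gamma$ with $\gamma q=p$. Then $\gamma p$ is a neighbour, so by Step 2 we may assume $\gamma p=q$. A unitary lift of $\gamma$ exchanges $v_p$ and $v_q$ up to scalars of modulus one. Therefore
$$\gamma(z,w)=\Bigl(-\frac1{\nu z},\ \frac{\theta w}{\sqrt\nu\,z}\Bigr),\qquad|\theta|=1 .$$

Consider the neighbour $y_1=(z_1,\ell)$, where $z_1=\frac12+\frac i2\ell^2$. In both cases $|z_1|^2=1/\nu$. By (2), $\nu(q,y_1)=\nu$, so $\gamma y_1$ is a neighbour. Its second coordinate $\theta\ell/(\sqrt\nu z_1)$ has modulus $\ell$ and lies in $\Lambda$. Hence $\theta\in\sqrt\nu z_1\mu_6$. After composing with a rotation in $\Gamma_p$, we have
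$$\gamma(z,w)=\bigl(-1/(\nu z),\ z_1w/z\bigr).$$
Thus the subgroup $\Gamma_0=\langle\Gamma_p,\gamma\rangle$ depends only on $\nu$.

*Step 5: $\Gamma=\Gamma_0$.* Let $y=(z,w)\neq p$ be any cusp point of $\Gamma$. Using $U$, arrange that $|w|^2\le\ell^2/3$ and $|\operatorname{Re}z|\le1/2$. This does not change $\nu(p,y)$. Since $\operatorname{Im}z=|w|^2/2$,
$$\nu|z|^2\le\frac\nu4+\frac1{12\nu}\le\frac79 .$$
By (2), $\nu(p,\gamma y)=\nu(q,y)\le\frac79\nu(p,y)$.

The nonzero values of $\nu(p,\cdot)$ are at least $1$, so repeating this process carries $y$ to $p$. Thus $\Gamma_0$ is transitive on the cusp points of $\Gamma$. It contains $\Gamma_p$, so it equals $\Gamma$. ∎

## 4. Curves on the toroidal compactification

### The log surface

Take a neat normal subgroup $\Gamma'\subset\Gamma$ of finite index. Its quotient has a smooth projective toroidal compactification, whose boundary is a disjoint union of elliptic curves. See [AMRT], and [Mok] for the non-arithmetic case.

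Let $X$ be the quotient of this compactification by $\Gamma/\Gamma'$. It is a projective surface with quotient singularities. Its boundary $D=D_1+\dots+D_c$ consists of disjoint irreducible curves.

Orbifold charts on $X\setminus D$ are open subsets of $\mathbb H$. Along the curve $D_j$ corresponding to $p=\infty$, we use the coordinates
$$(u,w),\qquad u=e^{2\pi iz},$$
with the action of $\Gamma_p/\langle T_p\rangle$. This group acts faithfully on $\{u=0\}$, so $D_j$ pulls back to the reduced divisor $\{u=0\}$.

Let $B=\sum(1-1/r_\alpha)B_\alpha$ be the branch divisor of the charts, and put
$$L=K_X+B+D .$$
In the charts, $K_X+B$ pulls back to the canonical divisor. Hence $(X,B+\sum a_jD_j)$ is klt whenever $0\le a_j<1$.

The divisor $L$ pulls back to the log canonical divisor of the smooth compactification. In particular it is nef, and $L\cdot D_j=0$. The proportionality theorem ([Mum]; see also [Hw, BT]) gives
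$$\operatorname{vol}(\Gamma\backslash\mathbb H)=\frac{8\pi^2}{9}L^2. \tag{6}$$

If the $j$-th cusp has type $(k_j,m_j)$, then
$$D_j^2=-k_j/m_j. \tag{7}$$
Indeed, before dividing by rotations, the normal bundle of $\mathbb C/\Lambda$ has the metric $e^{-4\pi h}=|u|^2e^{2\pi|w|^2}$. Its Chern form is $-i\,dw\wedge d\bar w$, so its degree is $-k_j$.

### Invariants of a curve

Let $C\not\subset D$ be an irreducible curve with normalization $S$ of genus $g$. Points of $S$ over $D$ are called *punctures*, and $S^\circ$ is their complement.

For $x\in S$, lift the corresponding branch of $C$ to a chart and normalize it. Let $n_x$ be the ramification index of this lifted branch over $S$. At a puncture, let $b_x\ge1$ be the vanishing order of $u$ on the lifted branch. Elsewhere put $b_x=0$. Then
$$D\cdot C=\sum_x b_x/n_x .$$

Call $x$ *special* if it is a puncture or if $n_x>1$. Define
$$\beta_x=1-\frac1{n_x}+\frac{b_x}{2n_x},\qquad 
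\chi=2g-2+\sum_{x\in S^\circ}\Bigl(1-\frac1{n_x}\Bigr)+\#\{\text{punctures}\}.$$
Every special point has $\beta_x\ge1/2$. Equality holds exactly at interior points with $n_x=2$ and at punctures with $n_x=b_x=1$.

Let $\widetilde C$ be the normalization of an irreducible component of the preimage of $C$ in $\mathbb H$, and let $G\subset\Gamma$ be its stabilizer. Then $\widetilde C\to S^\circ$ is a Galois branched covering with ramification indices $n_x$. Since $\widetilde C$ carries nonconstant bounded holomorphic functions, the orbifold $S^\circ$ is hyperbolic. Thus $\chi>0$. In particular, if $g=0$ there are at least three special points.

Call $C$ *geodesic* if $\widetilde C$ is a complex geodesic. Every component of $B$ is geodesic. Let $r=r_\alpha$ if $C=B_\alpha$, and let $r=1$ otherwise.

**Lemma 6.**

1. *We have $L\cdot C+C^2/r\ \ge\ 2g-2+\sum_{x\in S}(1-1/n_x)+D\cdot C$.*
2. *If $C$ is geodesic, then $L\cdot C=\frac32\chi$.*
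3. *If $C$ is not geodesic, then $L\cdot C\in\frac1N\mathbb Z$, where $N=\operatorname{lcm}_x(n_x)$.*

*Proof.* (1) In each chart, $K_X+B+C/r$ pulls back to $K+C'$, where $C'$ is the reduced preimage of $C$. By adjunction, the residue of a local generator of $K+C'$ has order at most zero on each normalized branch of $C'$.

Take a sufficiently divisible integer $M>0$. It follows that the residue of a local generator of $M(K_X+B+C/r)$ has a pole of order at least $M(1-1/n_x)$ at $x\in S$. Taking degrees and adding $D\cdot C$ gives the inequality.

(2) Up to constants, the invariant metric on $K_{\mathbb H}$ is $\|dz\wedge dw\|^2=h^3$. The Poincaré metric on a geodesic $\{w=\text{const}\}$ has $\|dz\|^2=h^2$. So the two curvature forms on the geodesic are in the ratio $3:2$.

The form $dz\wedge dw$ generates $L$ in the boundary charts, and $h$ grows only like $-\log|u|$. Thus the punctures contribute nothing when $L\cdot C$ is computed by integrating curvature. Gauss–Bonnet gives the claim.

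(3) Choose $K_X$ with support not containing $C$. Then $K_X+B+D$ does not contain $C$, and it pulls back to an integral divisor in each chart. Its local intersection number with $C$ at $x$ therefore lies in $\frac1{n_x}\mathbb Z$. ∎

### Monodromy

Suppose $C$ is not geodesic and $g=0$. Then $G$ acts faithfully on $\widetilde C$. It is generated by positively oriented local monodromies at the special points, whose product is $1$. At a puncture $x$, the $n_x$-th power of the monodromy is $T_p^{b_x}$ for some cusp point $p$.

Call an element of $\mathrm{PU}(2,1)$ a *pseudo-reflection* if it has a unitary lift fixing a two-dimensional subspace pointwise. Complex reflections and the elements $T_p$ are pseudo-reflections. So is every involution, since it has a lift with eigenvalues $1,1,-1$. In particular, the monodromy at a point with $\beta_x=1/2$ is a pseudo-reflection.

**Lemma 7.** *Suppose $C$ meets $D$ and is not geodesic. Then unitary lifts of a set of generators of $G$ have no common nonzero fixed vector. In particular, $G$ is not generated by two pseudo-reflections.*

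*Proof.* Suppose $v\neq0$ is a common fixed vector. The function
$$\varphi([x])=\frac{|\langle x,v\rangle|^2}{-\langle x,x\rangle}$$
on $\mathbb H$ is $G$-invariant. It is plurisubharmonic, because $-\log h$ is.

At each puncture, $G$ contains a nontrivial power of some $T_p$. This element fixes $[v]$, so $\langle v,v_p\rangle=0$. In coordinates with $p=\infty$ this means $v_3=0$. Hence
$$\varphi=\frac{|w\bar v_2-i\bar v_1|^2}{2h},$$
which tends to $0$ at the puncture.

So $\varphi$ induces a continuous nonnegative function on $S$ that vanishes at the punctures. By the maximum principle on $\widetilde C$, it vanishes identically. Thus $\widetilde C$ maps into the projective line $\mathbb P(v^\perp)$, and $C$ is geodesic. This is a contradiction.

The last assertion holds because two planes in $\mathbb C^3$ have nonzero intersection. ∎

### Extremal curves

**Proposition 8.** *Let $C$ be a general fibre of a fibration of $X$ over a curve, and suppose $C$ meets $D$. Then $C$ is not geodesic, and $(L-\frac12D)\cdot C\ge0$. If equality holds, then $g=0$ and there are exactly four special points, each with $\beta_x=1/2$.*

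*Proof.* The curve $C$ lies in the smooth locus of $X$ and meets $B+D$ transversally at general points. Adjunction gives
$$L\cdot C=\chi,\qquad (L-\tfrac12D)\cdot C=2g-2+\sum\beta_x .$$
Since $\chi>0$, Lemma 6(2) shows that $C$ is not geodesic.

If $g\ge1$, the second expression is positive. Suppose $g=0$. Each local monodromy is a complex reflection or some $T_p$. By Lemma 7 there are at least four special points. Each has $\beta_x\ge1/2$, which proves the claims. ∎

**Proposition 9.** *Suppose $C\not\subset D$, $C^2<0$ and $(L-\frac12D)\cdot C<0$. Then $C$ is geodesic, every puncture has $n_x=b_x=1$, and $S^\circ$ is a triangle orbifold of signature*
$$(2,3,\infty),\quad(2,4,\infty),\quad(2,5,\infty)\quad\text{or}\quad(2,\infty,\infty).$$

*Proof.* Since $L$ is nef, $C$ meets $D$. Lemma 6(1) gives $2g-2+\sum\beta_x<0$. Hence $g=0$, there are exactly three special points, and each has $\beta_x<1$. So $b_x=1$ at every puncture.

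The right side of Lemma 6(1) now equals $\chi$. Therefore
$$\chi<L\cdot C<\tfrac12D\cdot C. \tag{8}$$

Write $\beta_x=1-1/d_x$, where $d_x=n_x$ at interior points and $d_x=2n_x$ at punctures. The three integers $d_x\ge2$ satisfy $\sum1/d_x>1$. So they form one of the triples
$$(2,2,d),\quad(2,3,3),\quad(2,3,4),\quad(2,3,5).$$

Suppose $C$ is not geodesic. Lemma 7 excludes $(2,2,d)$. There is at least one puncture, and $d_x$ is even at punctures. This leaves five cases, where $\infty_n$ denotes a puncture with $n_x=n$.

| special points | $\chi$ | $\frac12D\cdot C$ | $N$ |
|---|---|---|---|
| $\infty_1,\,3,\,3$ | $1/3$ | $1/2$ | $3$ |
| $\infty_1,\,3,\,4$ | $5/12$ | $1/2$ | $12$ |
| $\infty_1,\,3,\,5$ | $7/15$ | $1/2$ | $15$ |
| $2,\,3,\,\infty_2$ | $1/6$ | $1/4$ | $6$ |
| $\infty_1,\,3,\,\infty_2$ | $2/3$ | $3/4$ | $6$ |

In no case does $\frac1N\mathbb Z$ meet the open interval $(\chi,\frac12D\cdot C)$. This contradicts (8) and Lemma 6(3).

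So $C$ is geodesic. By (8) and Lemma 6(2),
$$3\chi<D\cdot C=\sum_{\text{punctures}}1/n_x .$$

- With three punctures, $\chi=1$, and the inequality fails.
- With two punctures and a cone point of order $n$, it gives $3(1-1/n)<2$, so $n=2$. Then $D\cdot C>3/2$, so both punctures have $n_x=1$.
- With one puncture, $\chi\ge1/6$. So $D\cdot C>1/2$, and the puncture has $n_x=1$. Then $0<\chi<1/3$, so the cone orders are $(2,3)$, $(2,4)$ or $(2,5)$. ∎

## 5. A nef divisor

Let $t_j=t(p)$ for a cusp point $p$ corresponding to $D_j$.

**Theorem 10.** *The divisor $P=L-\sum_j t_jD_j$ is nef.*

*Proof.* The divisor $P=K_X+B+\sum(1-t_j)D_j$ is the log canonical divisor of a klt pair. Suppose it is not nef, and take the extremal contraction given by (B). The Picard number of $X$ is at least two, since $D_j^2<0$. So there is an irreducible curve $C$ with $P\cdot C<0$ that either is a general fibre of a fibration or satisfies $C^2<0$.

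By (7), $P\cdot D_j>0$, so $C\not\subset D$. Since $t_j\le1/2$, we have $(L-\frac12D)\cdot C<0$. Proposition 8 excludes the fibre case. So $C$ is one of the geodesic curves in Proposition 9.

Consider the Fuchsian triangle group by which $G$ acts on $\widetilde C$. Since $n_x=b_x=1$ at the punctures, the stabilizer of each of its cusps $p$ is generated by the restriction of $T_p$.

*Signature $(2,n,\infty)$ with $n=3,4,5$.* The group is conjugate to the group in (A) with $\lambda=2\cos(\pi/n)$. There the stabilizers of $\infty$ and $0$ are generated by $z\mapsto z+\lambda$ and $z\mapsto z/(1-\lambda z)$. Comparing with (4), the corresponding cusp points satisfy $\nu(p,q)=\lambda^2$. Hence
$$t(p)\le\tfrac32\bigl(\tfrac12-\tfrac1n\bigr)=L\cdot C,$$
and $P\cdot C=L\cdot C-t(p)\ge0$.

*Signature $(2,\infty,\infty)$.* The group is conjugate to the congruence group $\Gamma_0(2)$. The stabilizers of its two cusps are generated by $z\mapsto z+1$ and $z\mapsto z/(1-2z)$. The corresponding cusp points satisfy $\nu(p,q)=2$, so $t(p),t(q)\le3/8$. Hence
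$$P\cdot C=\tfrac34-t(p)-t(q)\ge0 .$$

Both cases contradict $P\cdot C<0$. ∎

## 6. Proof of Theorem 1

By (6), the desired inequality is $L^2\ge c/24$.

**Claim.** *If $L^2\le c/24$, then $\Gamma$ satisfies condition (I) or (II) of Proposition 5.*

The Claim implies the theorem. Together with Proposition 5, it shows that at most two conjugacy classes of lattices satisfy $L^2\le c/24$, and that they have one cusp. By (D), the Eisenstein–Picard group and its sister are two such classes, and they have $L^2=1/24$. So every other lattice has $L^2>c/24$.

*Proof of the Claim.* Assume (I) fails. By Lemma 3(4), the exception in Lemma 4 does not occur. Theorem 10, equation (7) and Lemma 4 give
$$L^2=P^2+\sum_j t_j^2\,\frac{k_j}{m_j}\ \ge\ \frac c{24}.$$
Hence $P^2=0$, and $t_j^2k_j/m_j=1/24$ for all $j$.

By (B), $P$ is semiample. Since $P^2=0$ and $P\cdot D_j>0$, it defines a fibration over a curve whose general fibre $C$ meets every $D_j$. We have
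$$0=P\cdot C=(L-\tfrac12D)\cdot C+\sum_j(\tfrac12-t_j)\,D_j\cdot C .$$
All terms on the right are nonnegative, by Proposition 8 and $t_j\le1/2$. So $t_j=1/2$ for all $j$. Consequently every cusp has type $(1,6)$, and
$$\nu(y,y')\ge3\quad\text{for all cusp points }y\ne y'. \tag{9}$$
It remains to find equivalent cusp points for which equality holds in (9).

By Proposition 8, $C$ is rational and not geodesic, and it has four special points, each with $\beta_x=1/2$. Lift their monodromies to $g_1,\dots,g_4\in\mathrm U(2,1)$, so that each $g_j$ is either some $T_y$ or an involution with eigenvalues $1,1,-1$. After a cyclic permutation, $g_1=T_p$ for a cusp point $p$. There is a scalar $\eta$ with
$$g_1g_2g_3g_4=\eta I .$$
Taking determinants gives $\eta^6=1$.

We show that $\eta\ne\pm1$. By Lemma 7, no choice of unitary lifts has a common nonzero fixed vector. The Hermitian form gives the same conclusion for the dual representation. So (C) applies to any lifts with product $I$.

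- If $\eta=1$, the sum of ranks in (C) is $4<6$, a contradiction.
- If $\eta=-1$, some $g_j$ is an involution, by determinants. Replacing it by $-g_j$ gives product $I$ and sum of ranks $5<6$, again a contradiction.

So $\eta$ is a primitive third or sixth root of unity.

A common fixed vector of $g_1,g_2$ is an eigenvector of $g_1g_2$ with eigenvalue $1$. A common fixed vector of $g_3,g_4$ is an eigenvector of $g_1g_2$ with eigenvalue $\eta$. So the eigenvalues of $g_1g_2$ are
$$1,\qquad\eta,\qquad\det(g_2)\,\eta^{-1}.$$
We now apply Lemma 3(1).

- If $g_2=T_q$, then $\nu(p,q)=2-\eta-\eta^{-1}\in\{1,3\}$. By (9), $\nu(p,q)=3$.
- If $g_2$ is an involution, then $(g_1g_2)^2=T_pT_q$ with $q=g_2p$. So $\nu(p,q)=2-\eta^2-\eta^{-2}=3$.

In either case put $(p,q)$ in standard position. Choose $N(a,s)\in\Gamma$ with $|a|=\ell$ and $|s|\le1/2$, and let $q'=N(a,s)q\neq q$. By (1) and (3),
$$\nu(q,q')\le9\bigl(\tfrac14+\tfrac1{12}\bigr)=3 .$$
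By (9), equality holds. The points $q$ and $q'$ are equivalent and have type $(1,6)$, so they satisfy (II). This proves the Claim and Theorem 1. ∎
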